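# Trace-norm semiclassical limit to Vlasov–Poisson for pure states and rough data, and the sharp rate for smooth data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove trace-norm convergence of the Hartree and Hartree–Fock dynamics to the Vlasov dynamics in three dimensions, for the potentials $\pm|x|^{-a}$ with $0<a\le1$. The result holds on any finite time interval and requires no regularity of the limiting distribution. It therefore covers Slater determinants. For a Fermi sea released from a trap, the rate is exactly $\hbar^{1/2}$ if $a<1$, and $\hbar^{1/2-o(1)}$ in the Coulomb case. We also bound the quantum density uniformly in $\hbar$ on any finite time interval. For smooth data we improve the known trace-norm rate for the Hartree equation from $\hbar$ to $\hbar^2$, and show that $\hbar^2$ is optimal.

## 1. Introduction

### 1.1 Setting

Let $K(x)=\kappa|x|^{-a}$ on $\mathbb R^3$, with $\kappa\in\mathbb R\setminus\{0\}$ and $0<a\le 1$. Let $0<\hbar\le1$ and $h=2\pi\hbar$. Write $q$ for the position operator, $p=-i\hbar\nabla$, and
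$$L=1+|p|^2,\qquad \|A\|_{\mathcal L^r}=(h^3\operatorname{Tr}|A|^r)^{1/r},\qquad \rho_A(y)=h^3A(y,y).$$
The operator norm is $\|A\|$. We compare the Hartree ($\theta=0$) or Hartree–Fock ($\theta=1$) equation
$$i\hbar\,\partial_t\omega_t=[H_t,\omega_t],\qquad H_t=\tfrac12|p|^2+K*\rho_{\omega_t}-\theta X_{\omega_t},\tag{H}$$
where $X_A(y,y')=h^3K(y-y')A(y,y')$, with the Vlasov equation in $z=(x,\xi)\in\mathbb R^6$,
$$\partial_tf+\xi\cdot\nabla_xf+E\cdot\nabla_\xi f=0,\qquad E=-\nabla K*\rho_f,\qquad \rho_f=\int f\,d\xi.\tag{V}$$
In the fermionic scaling $\hbar=N^{-1/3}$ of [S], $\|A\|_{\mathcal L^1}=(2\pi)^3N^{-1}\operatorname{Tr}|A|$.

We always take $\omega_0\ge0$ with $\operatorname{Tr}L\omega_0L<\infty$; no uniformity in $\hbar$ is required of this trace. It is standard that (H) then has a unique global solution with $t\mapsto L\omega_tL$ continuous in trace norm (see [BDF, IZL]). Indeed, the energy controls the $H^1$ norms of the orbitals, and $H^2$ regularity persists because $\|u\,K*(vw)\|_{H^2}\le C\|u\|_{H^2}\|v\|_{H^1}\|w\|_{H^1}$. We have $\omega_t=U_t\omega_0U_t^*$, where $U_t$ is the unitary propagator of $H_t$.

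The Weyl quantization $\operatorname{Op}(g)$ has kernel $h^{-3}\int g(\frac{y+y'}2,\xi)e^{i\xi\cdot(y-y')/\hbar}d\xi$. It is an isometry from $L^2$ onto $\mathcal L^2$, and its inverse is the Wigner transform $A\mapsto W_A$. Put
$$D_zu(y)=e^{i\xi\cdot y/\hbar}u(y-x),\qquad \phi(y)=(\pi\hbar)^{-3/4}e^{-|y|^2/2\hbar},\qquad P_z=|D_z\phi\rangle\langle D_z\phi|.$$
The Toeplitz quantization and the Husimi transform are
$$\mathsf T(g)=h^{-3}\int g(z)P_z\,dz,\qquad m_A(z)=\operatorname{Tr}(AP_z).$$
For rough $g$ we use $\mathsf T(g)$, since $\operatorname{Op}(g)$ need not be trace class.

### 1.2 Previous results

**Smooth mixed states.** Benedikter, Porta, Saffirio and Schlein [BPSS] proved trace-norm convergence for regular potentials. Saffirio [S] treated $a<1/2$, with a rate $\hbar^\gamma$, $\gamma<13/20$. The best trace-norm result I know is due to Lafleche and Saffirio [LS]. For $a\le1$ and every $T$ they prove
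$$\sup_{t\le T}\|\omega_t-\operatorname{Op}(f_t)\|_{\mathcal L^1}\le C\big(\|\omega_0-\operatorname{Op}(f_0)\|_{\mathcal L^1}+\hbar\big).$$
In the Coulomb case they require thirteen derivatives of $f_0$. They expected the rate $\hbar$ to be optimal.

The rate $\hbar$ was later obtained for regular data in $\mathcal L^2$ [CLS], and with a magnetic field [CY]. Higher-order results are known in other settings: for smooth potentials [AKN], in Sobolev norms at positive density [Sm], and in $\mathcal L^2$ for small data and $1<a<5/3$ [HH].

**Pure states and rough data.** A strong limit of projections is an indicator function, so the estimates above do not apply to Slater determinants. For such data and Coulomb forces, the results I know concern weak topologies. Lions and Paul [LPa] proved weak convergence along subsequences. Lafleche [L] and Iacobelli and Lafleche [IL] obtained rates in a quantum Wasserstein pseudometric, the best being $\sqrt\hbar\,e^{C\sqrt{|\log\hbar|}}$. These rates need an $\hbar$-uniform bound on $\|\rho_{\omega_t}\|_\infty$, which [L] provides only for short times. Uniform propagation of higher moments for all times is stated as an open problem in [IL].

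### 1.3 New results

Define
$$\mathcal M(A)=\|A\|_{\mathcal L^1}+\|LAL\|,\qquad \|u\|_Z=\|u\|_{L^1}+\|\langle\xi\rangle^{7/2}u\|_{L^\infty},$$
and the negative Sobolev norm
$$\|u\|_{Z^{-1}}=\inf\{\|\sigma\|_Z+\|J\|_Z:\ u=\sigma+\operatorname{div}_zJ\}.$$
For $0<r\le1$, let $\lambda(r)=1$ if $a<1$, and $\lambda(r)=\sqrt{\log(e/r)}$ if $a=1$.

We consider real weak solutions $f\in C([0,T];L^1)$ of (V) with
$$\|f_t\|_{L^1}+\|\langle\xi\rangle^4f_t\|_{L^\infty}\le M\qquad(0\le t\le T).\tag{1.1}$$
Such a solution exists for every $T$, with $M=M(K,M_0,T)$, whenever
$$0\le f_0\le M_0\langle\xi\rangle^{-4},\qquad \int\langle\xi\rangle^7f_0\le M_0.\tag{1.2}$$
For $a=1$ this follows from Lions and Perthame [LPe]: a moment of order greater than $6$ is propagated, so $E$ is bounded and velocities change by a bounded amount. For the adaptation to $a<1$, see [S, LS].

Under (1.1), $E$ is bounded and log-Lipschitz, and $f$ is transported by the measure-preserving flow $\Psi_t$ of $(\xi,E)$ [DL]. Let
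$$\mu(r)=\sup_{|w|\le r}\|f_0(\cdot+w)-f_0\|_{L^1}.$$
For every integrable $f_0$, $\mu(r)\to0$ as $r\to0$.

**Theorem 1.** Let $\theta\in\{0,1\}$ and $M,T>0$. There are $C,\delta_0>0$, depending only on $K,M,T$, with the following property. Suppose that $f$ satisfies (1.1), that $\mathcal M(\omega_0)\le M$, and that
$$\delta:=\sqrt\hbar+\|m_{\omega_0}-f_0\|_{Z^{-1}}\le\delta_0.$$
Put $\bar\delta=\delta e^{C\lambda(\delta)}$. Then for $0\le t\le T$,
$$\|LU_tL^{-1}\|+\|\rho_{\omega_t}\|_\infty\le C,\qquad \|\nabla K*(\rho_{\omega_t}-\rho_{f_t})\|_\infty\le\bar\delta,\tag{1.3}$$
$$\|\omega_t-\mathsf T(f_t)\|_{\mathcal L^1}\le\|\omega_0-\mathsf T(f_0)\|_{\mathcal L^1}+C\mu(\bar\delta)+C\hbar.\tag{1.4}$$
Moreover, $\|m_{\omega_t}-f_t\|_{L^1}+\|W_{\omega_t}-f_t\|_{L^2}^2$ is at most $C$ times the right side of (1.4).

**Corollary 2.** Let $f$ be independent of $\hbar$ and satisfy (1.1) and (1.2). Put $d_\hbar(t)=\|\omega_t-\mathsf T(f_t)\|_{\mathcal L^1}$. The following hold uniformly on $[0,T]$ as $\hbar\to0$.

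1. *No regularity.* If $\mathcal M(\omega_0)$ is bounded and $d_\hbar(0)\to0$, then $d_\hbar(t)\to0$.
2. *Fractional regularity.* If $\omega_0=\mathsf T(f_0)$ and $\mu(r)\le Cr^s$ with $0<s\le1$, then $d_\hbar(t)\le \hbar^{s/2}e^{C\lambda(\hbar)}$.
3. *Fermi seas.* Let $V_{\rm ext}$ be smooth, with bounded derivatives of every order $\ge2$. Assume $V_{\rm ext}\ge c|x|^2-C$ with $c>0$, $\min V_{\rm ext}<0$, and $\nabla V_{\rm ext}\ne0$ on $\{V_{\rm ext}=0\}$. If
$$\omega_0=\mathbf 1(\tfrac12|p|^2+V_{\rm ext}\le0),\qquad f_0=\mathbf 1(\tfrac12|\xi|^2+V_{\rm ext}(x)\le0),$$
then, for some $c'>0$,
$$c'\sqrt\hbar\le d_\hbar(t)\le\sqrt\hbar\,e^{C\lambda(\hbar)}.$$

The factor $e^{C\lambda(\hbar)}$ is a constant for $a<1$, and is $\hbar^{-o(1)}$ for $a=1$. I do not know whether it can be removed when $a=1$.

**Corollary 3.** Let $a=1$ and $\|L\omega_0L\|+h^3\operatorname{Tr}(\langle p\rangle^7\omega_0)\le M_0$. For every $T$ there are $C,\hbar_0>0$, depending only on $K,M_0,T$, such that
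$$\|\rho_{\omega_t}\|_\infty+h^3\operatorname{Tr}(|p|^4\omega_t)\le C\qquad(0\le t\le T,\ \hbar\le\hbar_0).$$

For smooth data, write $\|g\|_{H^n_4}=\sum_{|\beta|\le n}\|\langle z\rangle^4\partial^\beta g\|_{L^2}$.

**Theorem 4.** Let $\theta=0$, and let $f$ be a real solution of (V) with $\sup_{t\le T}\|f_t\|_{H^5_4}\le M$. Then every solution of (H) satisfies
$$\sup_{t\le T}\|\omega_t-\operatorname{Op}(f_t)\|_{\mathcal L^1}\le C(K,M,T)\big(\|\omega_0-\operatorname{Op}(f_0)\|_{\mathcal L^1}+\hbar^2\big).$$
If $f$ is independent of $\hbar$ and $\int f_0\neq0$, then every family of solutions of (H) satisfies
$$\liminf_{\hbar\to0}\ \hbar^{-2}\sup_{t\le T}\|\omega_t-\operatorname{Op}(f_t)\|_{\mathcal L^1}>0.$$

The $H^5_4$ bound holds for all $T$ under the assumptions of [S] or of [LS], by the regularity results in their appendices. Thus, for the Hartree equation with $0<a\le 1$, Theorem 4 improves both results under their own hypotheses.

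**Method.** The proof of Theorem 1 rests on a loop of three estimates.

- A bound on the quantum force field propagates $\mathcal M(\omega_t)$.
- While $\mathcal M(\omega_t)$ is bounded, the Husimi function solves (V) up to a small error in $Z^{-1}$.
- A stability estimate in $Z^{-1}$ then shows that the quantum field is uniformly close to the classical field, which is bounded on all of $[0,T]$.

Several ingredients come from earlier work. The Gaussian decomposition of $K$ goes back to [FL], and identity (2.4) is used in [PRSS, S]. Weighted operator norms are used to bound the density in [L]. Husimi equations with remainders in divergence form appear in [CLL]. Weighting positions by $\sqrt{|\log\delta|}$ is an idea of [LaP, I, IL]. The upper bound in Theorem 4 follows the scheme of [BPSS, S, LS].

## 2. Preliminaries

Throughout, $\ell=\sqrt\hbar$.

### 2.1 The potential

With $c_K=2\kappa/\Gamma(a/2)$, set
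$$K_r(x)=c_K\int_r^\infty e^{-|x|^2/\tau^2}\,\frac{d\tau}{\tau^{1+a}},\qquad\text{so that }K_0=K.\tag{2.1}$$
Then $|\partial^\beta K_r(x)|\le C_\beta(r+|x|)^{-a-|\beta|}$. Also $K-K_r=r^{-a}(K-K_1)(\cdot/r)$, where $K-K_1\in W^{1,1}$ and $\Delta(K-K_1)$ is a finite measure.

Hence, for $0<r\le1$, $\|\rho\|_{L^1\cap L^\infty}\le1$ and $V=(K-K_r)*\rho$,
$$\|V\|_\infty+r\|\nabla V\|_\infty+r^2\|\Delta V\|_\infty\le Cr^2,\tag{2.2}$$
$$\|K_r*\rho\|_{W^{1,\infty}}\le C,\qquad\|\partial^\beta K_r*\rho\|_\infty\le C_\beta\lambda(r)^2r^{2-|\beta|}\quad(|\beta|\ge2).\tag{2.3}$$
Taking $r=1$ shows that $K*\rho$, its gradient and its Laplacian are bounded.

For fixed $r>0$, put $\gamma_s(y)=e^{-s|y|^2/r^2}$ and $\zeta_s(y)=r^{-2}y\,\gamma_s(y)$. Differentiating $\gamma_s(y)\gamma_{1-s}(y')$ in $s$ gives
$$\gamma_1(y)-\gamma_1(y')=-(y-y')\cdot\int_0^1\big(\zeta_s(y)\gamma_{1-s}(y')+\gamma_{1-s}(y)\zeta_s(y')\big)ds.\tag{2.4}$$

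### 2.2 Weighted operator bounds

For a function $\varphi(y)$ we have $\|\varphi L^{-1}\|_{\mathcal L^2}=C\|\varphi\|_{L^2}$, since $\langle\xi\rangle^{-4}$ is integrable. For self-adjoint $A$ we have $\pm A\le\|LAL\|L^{-2}$. Therefore
$$\|\rho_A\|_{L^1\cap L^\infty}\le C\mathcal M(A).\tag{2.5}$$
From $[L,V]=-2i\hbar\nabla V\cdot p-\hbar^2\Delta V$ we obtain
$$\|[L,V]L^{-1}\|\le\hbar\|\nabla V\|_\infty+\hbar^2\|\Delta V\|_\infty.\tag{2.6}$$

**Lemma 5.** $\|LX_A\|\le C\hbar^2\|LAL\|$.

*Proof.* For $r>0$, $\widehat{K_r}$ is integrable and $|\widehat{K_r}(k)|\le C|k|^{a-3}$. Expand $K_r$ in plane waves, put $\eta=\hbar k$, and let $r\to0$. For Schwartz functions $u,v$ this gives
$$|\langle u,X_Av\rangle|\le C\hbar^{3-a}\|LAL\|\int|\eta|^{a-3}\|\langle p-\eta\rangle^{-2}u\|\,\|\langle p-\eta\rangle^{-2}v\|\,d\eta.$$
Let $w_\pm(\eta)=|\eta|^{a-3}\langle\eta\rangle^{\pm(1+a)}$. Both weights are locally integrable. At infinity, $w_-=O(|\eta|^{-4})$ and $w_+=O(1)$. Hence
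$$w_-*\langle\cdot\rangle^{-4}\le C\langle\cdot\rangle^{-4},\qquad w_+*\langle\cdot\rangle^{-4}\le C.$$
Since $|\eta|^{a-3}=\sqrt{w_-w_+}$, Cauchy–Schwarz bounds the integral by $C\|L^{-1}u\|\|v\|$. ∎

Write $F_t=-\nabla K*\rho_{\omega_t}$ for the quantum force field.

**Lemma 6.** With $C_0$ depending only on $K$,
$$\|LU_tL^{-1}\|\le\exp\int_0^t\big(\|F_s\|_\infty+C_0\hbar\,\mathcal M(\omega_s)\big)ds.$$

*Proof.* By (2.5), (2.6) and Lemma 5, $B_t=H_t-\frac12|p|^2$ is bounded and norm continuous in $t$, both on $L^2$ and on $H^2$. So $U_t$ preserves $H^2$, and $LU_tL^{-1}$ is the propagator of $H_t+[L,B_t]L^{-1}$. The same estimates give
$$\hbar^{-1}\|[L,B_t]L^{-1}\|\le\|F_t\|_\infty+C_0\hbar\,\mathcal M(\omega_t).$$
Apply Duhamel's formula relative to $U_t$, then Grönwall's lemma. ∎

### 2.3 Coherent states

We use the resolution of the identity
$$h^{-3}\int|D_zu\rangle\langle D_zu|\,dz=\|u\|^2$$
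and the following standard facts.

- $\|\mathsf T(g)\|_{\mathcal L^1}\le\|g\|_{L^1}$, $\|\mathsf T(g)\|\le\|g\|_\infty$ and $\|m_A\|_{L^1}\le\|A\|_{\mathcal L^1}$.
- $\int m_A\,d\xi=|\phi|^2*\rho_A$.
- $m_{\mathsf T(g)}=G*g$ and $W_{\mathsf T(g)}=G'*g$, where $G=h^{-3}e^{-|z|^2/2\hbar}$ and $G'=(\pi\hbar)^{-3}e^{-|z|^2/\hbar}$.
- If $g=g(\xi)$, then $\mathsf T(g)=(|\phi|^2*g)(p)$.

Say that a family of operators $(R_z)$ has **size at most $b$** if
$$R_z=\int c(x,\alpha)\,|D_zu_\alpha\rangle\langle D_zv_\alpha|\,d\nu(\alpha),\qquad|c|\le1,\qquad\int\|Lu_\alpha\|\|Lv_\alpha\|\,d\nu\le b,$$
where $u_\alpha$, $v_\alpha$ and the positive measure $\nu$ do not depend on $z$. Sizes are subadditive, and $(P_z)$ has size at most $C$. A family of size at most $b$ satisfies
$$\operatorname{Tr}|R_z|\le b,\qquad \int|\operatorname{Tr}AR_z|\,dz\le b\|A\|_{\mathcal L^1},\qquad|\operatorname{Tr}AR_z|\le4b\langle\xi\rangle^{-4}\|LAL\|.\tag{2.7}$$
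The first bound is immediate. The second follows from the singular value decomposition of $A$, Cauchy–Schwarz and the resolution of the identity. The third follows from Peetre's inequality, which gives
$$\|L^{-1}D_zu\|=\|\langle p+\xi\rangle^{-2}u\|\le2\langle\xi\rangle^{-2}\|Lu\|.$$

## 3. A commutator expansion for bounded densities

The next proposition is the main estimate. It uses no derivative of $\rho$.

**Proposition 7.** Let $\rho\in L^1\cap L^\infty$. As distributions in $z$,
$$\tfrac i\hbar\big[\tfrac12|p|^2+K_\hbar*\rho,\,P_z\big]=-\xi\cdot\nabla_xP_z+(\nabla K_\ell*\rho)(x)\cdot\nabla_\xi P_z+\operatorname{div}_zR_z,$$
where each component of $(R_z)$ has size at most $C\ell\lambda(\ell)^2(1+\|\rho\|_{L^1\cap L^\infty})$.

*Proof.* **Kinetic term.** Since $\frac i\hbar[p,P_z]=-\nabla_xP_z$,
$$\tfrac i\hbar[\tfrac12|p|^2,P_z]=-\xi\cdot\nabla_xP_z-\tfrac12\operatorname{div}_x\big((p-\xi)P_z+P_z(p-\xi)\big).$$
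The last family has size at most $C\ell$, because $(p-\xi)D_z\phi=D_zp\phi$ and $\|Lp\phi\|\le C\ell$.

For the potential term we may assume $\|\rho\|_{L^1\cap L^\infty}\le1$, by linearity. Suppose that
$$V(x+y)-V(x+y')=(y-y')\cdot\Theta_x(y,y'),$$
and let $S_x$ have kernel $\Theta_x(y,y')\phi(y)\phi(y')$. Comparing kernels gives
$$\tfrac i\hbar[V,P_z]=\operatorname{div}_\xi(D_zS_xD_z^*).\tag{3.1}$$
We apply (3.1) to the two parts of $K_\hbar=K_\ell+(K_\hbar-K_\ell)$.

**Scales above $\ell$.** For $V=K_\ell*\rho$, take $\Theta_x=\nabla V(x)+\Theta'_x$ with
$$\Theta_x'(y,y')=\int_0^1\big(\nabla V(x+sy+(1-s)y')-\nabla V(x)\big)ds.$$
The constant part gives $\nabla V(x)\cdot\nabla_\xi P_z$.

The function $(u,u')\mapsto(\ell\lambda(\ell)^2)^{-1}\Theta'_x(\ell u,\ell u')$ vanishes at the origin. By (2.3), its derivatives of each positive order are bounded uniformly in $x$ and $\hbar$. Its product with $e^{-(|u|^2+|u'|^2)/2}$ therefore stays in a bounded subset of the Schwartz space.

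Expand this product in Hermite functions $\psi_\alpha(u)\psi_{\alpha'}(u')$, with $\alpha,\alpha'\in\mathbb N^3$. The coefficients are bounded by $C\langle\alpha\rangle^{-5}\langle\alpha'\rangle^{-5}$, uniformly in $x$. Also $\|L(\ell^{-3/2}\psi_\alpha(\cdot/\ell))\|\le C\langle\alpha\rangle$. Summing, the family arising from $\Theta'_x$ has size at most $C\ell\lambda(\ell)^2$.

**Scales between $\hbar$ and $\ell$.** For $V=(K_\hbar-K_\ell)*\rho$,
$$V(x+y)=c_K\int_\hbar^\ell\frac{dr}{r^{1+a}}\int\rho(x+w)\,\gamma_1(y-w)\,dw.$$
Use (2.4) to define $\Theta_x$. The only dependence on $x$ is through the coefficient $\rho(x+w)$, which is bounded by $1$. The family in (3.1) thus has size at most
$$C\int_\hbar^\ell\frac{dr}{r^{1+a}}\int_0^1I(r,s)\,ds,\qquad I(r,s)=\int\|L(\zeta_s(\cdot-w)\phi)\|\,\|L(\gamma_{1-s}(\cdot-w)\phi)\|\,dw.$$

Put $\tilde\phi(y)=\ell^{-3/2}e^{-|y|^2/4\ell^2}$. Since $r,\ell\ge\hbar$, we have the pointwise bounds
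$$|L(\gamma_s(\cdot-w)\phi)|+r\sqrt s\,|L(\zeta_s(\cdot-w)\phi)|\le C\gamma_{s/2}(\cdot-w)\tilde\phi.$$
Let $n_s(w)=\|\gamma_{s/2}(\cdot-w)\tilde\phi\|_{L^2}$, so that $I(r,s)\le Cr^{-1}s^{-1/2}\int n_sn_{1-s}\,dw$. With $r_s=r/\sqrt s$, a Gaussian integration gives
$$n_s(w)^2=C\,r_s^3(r_s^2+2\ell^2)^{-3/2}e^{-|w|^2/(r_s^2+2\ell^2)}.$$
Hence $\|n_s\|_\infty\le C$ and $\|n_s\|_{L^2}\le Cr^{3/2}s^{-3/4}$. For $s\ge\frac12$ we also have $\|n_s\|_{L^1}\le C(r\ell)^{3/2}$.

Let $s_0=r^2/(2\ell^2)\le\frac12$. Use the $L^\infty$ and $L^1$ bounds for $s\le s_0$, and the $L^2$ bounds for $s>s_0$:
$$\int_0^1I\,ds\le Cr^{1/2}\ell^{3/2}\int_0^{s_0}\frac{ds}{\sqrt s}+Cr^2\int_{s_0}^1\frac{ds}{s^{5/4}(1-s)^{3/4}}\le Cr^{3/2}\ell^{1/2}.$$
The size is therefore at most $C\ell^{1/2}\int_0^\ell r^{1/2-a}dr\le C\ell$. ∎

The part of $H_t$ not covered by Proposition 7 is
$$Y_t=(K-K_\hbar)*\rho_{\omega_t}-\theta X_{\omega_t}.$$
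By (2.2), (2.5), (2.6) and Lemma 5,
$$\|Y_t\|+\|LY_tL^{-1}\|\le C\hbar^2\mathcal M(\omega_t).\tag{3.2}$$

## 4. Proof of Theorem 1

Assume $\delta\le1$. Write $\lambda=\lambda(\delta)\ge1$ and $m_t=m_{\omega_t}$, and set
$$E^r=-\nabla K_r*\rho_f,\qquad F^r=-\nabla K_r*\rho_\omega,\qquad Q(t)=\|F_t-E_t\|_\infty.$$
Since $r\lambda(r)^2$ is increasing and $\ell\le\delta$, we have $\ell\lambda(\ell)^2\le\delta\lambda^2$.

Choose $b=b(K,M)$ with $\|E_t\|_\infty\le b$ on $[0,T]$, and put $M'=2Me^{2(b+2)T}$. Let $T_*\le T$ be the largest time such that $\mathcal M(\omega_t)\le M'$ on $[0,T_*]$. In Steps 1 and 2 we work on $[0,T_*]$. The constants there depend on $K,M,T$, but not on $T_*$.

**Step 1: the Husimi equation.** We have $\partial_tm_t(z)=\operatorname{Tr}(\omega_t\frac i\hbar[H_t,P_z])$. Proposition 7 with $\rho=\rho_{\omega_t}$ gives
$$\partial_tm+\xi\cdot\nabla_xm+F^\ell\cdot\nabla_\xi m=\operatorname{div}_zj+\sigma,$$
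where $j_t(z)=\operatorname{Tr}(\omega_tR_z)$ and $\sigma_t$ is the Husimi transform of $\frac i\hbar[\omega_t,Y_t]$. By (3.2) and its adjoint, $\mathcal M([\omega_t,Y_t])\le C\hbar^2$. So (2.7) gives
$$\|m_t\|_Z\le C,\qquad\|j_t\|_Z\le C\delta\lambda^2,\qquad\|\sigma_t\|_Z\le C\hbar.\tag{4.1}$$

**Step 2: stability of the field.** Let $\Phi_{t,s}$ be the flow of $(\xi,E^\delta_t(x))$ from time $s$ to time $t$. It is smooth in $z$, preserves measure, and changes $\xi$ by at most $C$. Hence composition with $\Phi_{t,s}$ is uniformly bounded on $Z$.

By (2.3), $\|\nabla E^\delta\|_\infty\le C\lambda^2$. In the norm $|(x,\xi)|_\lambda=\lambda|x|+|\xi|$, the linearized flow therefore satisfies
$$|D\Phi_{t,s}\,v|_\lambda\le e^{C_1\lambda|t-s|}|v|_\lambda.\tag{4.2}$$

The difference $u=m-f$ solves
$$(\partial_t+\xi\cdot\nabla_x+E^\delta\cdot\nabla_\xi)u=\operatorname{div}_zJ+\sigma,$$
$$J=j+\big(0,\ (E^\delta-F^\ell)m-(E^\delta-E)f\big).$$
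By (2.2), $\|E^\delta-E\|_\infty+\|F^\ell-F\|_\infty\le C\delta$. Together with (4.1), this gives
$$\big\||J_t|_\lambda\big\|_Z\le C\big(Q(t)+\lambda^3\delta\big).$$

Write $u_0=\sigma^{\rm in}+\operatorname{div}_zJ^{\rm in}$ with $\|\sigma^{\rm in}\|_Z+\|J^{\rm in}\|_Z\le2\delta$. Duhamel's formula, in the sense of distributions, reads
$$u_t=u_0\circ\Phi_{0,t}+\int_0^t(\operatorname{div}_zJ_s+\sigma_s)\circ\Phi_{s,t}\,ds.$$
Because the flow preserves measure,
$$(\operatorname{div}J)\circ\Phi_{s,t}=\operatorname{div}\big((D\Phi_{t,s}J)\circ\Phi_{s,t}\big).$$
Thus $u_t=\bar\sigma_t+\operatorname{div}_z\bar J_t$, with $\bar J_t\in Z$ and $\|\bar\sigma_t\|_Z\le C\delta$. By (4.2), the position component $\bar J^x_t$ satisfies
$$\lambda\|\bar J_t^x\|_Z\le C\lambda^3\delta e^{C_1\lambda t}+C\int_0^te^{C_1\lambda(t-s)}Q(s)\,ds.\tag{4.3}$$

Integration in $\xi$ maps $Z$ boundedly into $L^1\cap L^\infty$, since $7/2>3$. It gives
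$$|\phi|^2*\rho_{\omega_t}-\rho_{f_t}=\int\bar\sigma_t\,d\xi+\operatorname{div}_x\int\bar J^x_t\,d\xi.$$
Convolve with $\nabla K_\delta$ and use (2.3):
$$\big\||\phi|^2*F_t^\delta-E_t^\delta\big\|_\infty\le C\delta+C\lambda^2\|\bar J^x_t\|_Z.$$
By (2.2) and (2.3) we also have $\||\phi|^2*F^\delta_t-F_t\|_\infty\le C\lambda^2\ell+C\delta$. Combining these bounds with (4.3),
$$Q(t)\le C\lambda^4\delta e^{C_1\lambda t}+C\lambda\int_0^te^{C_1\lambda(t-s)}Q(s)\,ds.$$
Grönwall's lemma, applied to $e^{-C_1\lambda t}Q(t)$, yields
$$Q(t)\le\delta e^{C_2\lambda}\qquad(0\le t\le T_*).\tag{4.4}$$

**Step 3: closing the loop.** Choose $\delta_0\le 1$ so that $\delta\le\delta_0$ implies $\delta e^{C_2\lambda(\delta)}\le1$ and $C_0M'\delta^2\le1$. Since $\hbar\le\delta^2$, Lemma 6 and (4.4) give
$$\|LU_tL^{-1}\|\le e^{(b+2)T}\qquad(0\le t\le T_*).$$
The trace norm of $\omega_t$ is conserved, so $\mathcal M(\omega_t)\le M'/2$ on $[0,T_*]$. By continuity, $T_*=T$. Together with (2.5) and (4.4), this proves (1.3).

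**Step 4: the trace norm.** Let $g_0\in C_c^\infty(\mathbb R^6)$ and $g_t=g_0\circ\Phi_{0,t}$. By (4.2), $\|\nabla g_t\|_{L^1}\le e^{C\lambda}\|\nabla g_0\|_{L^1}$. Integrating Proposition 7 against $h^{-3}g_t$ gives
$$\partial_t\mathsf T(g_t)+\tfrac i\hbar[H_t,\mathsf T(g_t)]=\mathsf T\big((F^\ell-E^\delta)\cdot\nabla_\xi g_t\big)-h^{-3}\!\int\nabla g_t\cdot R_z\,dz+\tfrac i\hbar[Y_t,\mathsf T(g_t)].$$
Estimate the three terms on the right by (4.4), (2.7) and (3.2), respectively. Duhamel's formula then gives
$$\|U_t\mathsf T(g_0)U_t^*-\mathsf T(g_t)\|_{\mathcal L^1}\le\delta e^{C\lambda}\|\nabla g_0\|_{L^1}+C\hbar\|g_0\|_{L^1}.\tag{4.5}$$
On the classical side, $f_t\circ\Psi_t=f_0$ and
$$g_t\circ\Psi_t-g_0=\int_0^t\big((E_s-E_s^\delta)\cdot\nabla_\xi g_s\big)\circ\Psi_s\,ds.$$
Therefore
$$\|f_t-g_t\|_{L^1}\le\|f_0-g_0\|_{L^1}+\delta e^{C\lambda}\|\nabla g_0\|_{L^1}.\tag{4.6}$$

Both estimates extend by density to $g_0\in W^{1,1}$. Fix $\bar\delta=\delta e^{C\lambda}$ with $C$ larger than all the exponents above. Let $g_0$ be a standard mollification of $f_0$ at scale $\bar\delta$. Then
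$$\|f_0-g_0\|_{L^1}+\bar\delta\|\nabla g_0\|_{L^1}\le C\mu(\bar\delta).$$
Now (1.4) follows from (4.5), (4.6), the unitarity of $U_t$ and $\|\mathsf T(g)\|_{\mathcal L^1}\le\|g\|_{L^1}$.

For the last assertion, note that $\|\omega_t-\mathsf T(f_t)\|\le2M$. Hence
$$\|m_t-G*f_t\|_{L^1}+\|W_{\omega_t}-G'*f_t\|_{L^2}^2\le C\|\omega_t-\mathsf T(f_t)\|_{\mathcal L^1}.$$
Moreover,
$$\|G*f_t-f_t\|_{L^1}\le2\|f_t-g_t\|_{L^1}+C\ell\|\nabla g_t\|_{L^1}\le C\mu(\bar\delta).$$
The same holds with $G'$. Since $|f_t|\le M$, it follows that $\|G'*f_t-f_t\|^2_{L^2}\le C\mu(\bar\delta)$. ∎

## 5. Proofs of the corollaries

For a probability density $\chi$ on $\mathbb R^6$,
$$u-\chi*u=\operatorname{div}\int\!\!\int_0^1 w\,\chi(w)\,u(\cdot-sw)\,ds\,dw.$$
Hence
$$\|u-\chi*u\|_{Z^{-1}}\le C\|u\|_Z\int|w|\langle w\rangle^{7/2}\chi(w)\,dw.\tag{5.1}$$

**Corollary 2(1).** Let $u=m_{\omega_0}-f_0$. By (2.7), $|u|\le C\langle\xi\rangle^{-4}$. Also
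$$\|u\|_{L^1}\le d_\hbar(0)+\|G*f_0-f_0\|_{L^1}\to0.$$
For a standard mollifier $\chi_r$ at scale $r\le1$,
$$|\chi_r*u|\le C\min\big(r^{-6}\|u\|_{L^1},\langle\xi\rangle^{-4}\big)\le C(r^{-6}\|u\|_{L^1})^{1/8}\langle\xi\rangle^{-7/2}.$$
With $r=\|u\|_{L^1}^{1/14}$, (5.1) gives $\|u\|_{Z^{-1}}\le C\|u\|_{L^1}^{1/14}$. Thus $\delta\to0$, hence $\bar\delta\to0$, and (1.4) applies. ∎

**Corollary 2(2).** We have $\omega_0\le M_0\mathsf T(\langle\xi\rangle^{-4})\le CL^{-2}$, so $\mathcal M(\omega_0)\le C$. Since $m_{\omega_0}=G*f_0$, (5.1) gives $\delta\le C\ell$. Apply (1.4). ∎

**Corollary 2(3).** Write $\mathsf H=\frac12|p|^2+V_{\rm ext}$ and $\mathcal H(z)=\frac12|\xi|^2+V_{\rm ext}(x)$. The set $\Omega=\{\mathcal H\le0\}$ is compact with smooth boundary, so $\mu(r)\le Cr$. For the upper bound it suffices to prove
$$\|L\omega_0\|\le C,\qquad\|\omega_0-\mathsf T(f_0)\|_{\mathcal L^1}+\|m_{\omega_0}-f_0\|_{Z^{-1}}\le C\ell.\tag{5.2}$$

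The projection $\omega_0$ has finite rank. Choose a constant $C'$ with $V=V_{\rm ext}+C'\ge0$. Then
$$\operatorname{Re}\langle|p|^2u,Vu\rangle=\int V|pu|^2-\tfrac{\hbar^2}2\int\Delta V\,|u|^2\ge-C\|u\|^2.$$
Hence $\||p|^2u\|^2\le4\|(\mathsf H+C')u\|^2+C\|u\|^2$. This proves the first bound in (5.2).

Let $\epsilon(z)=\|(\omega_0-f_0(z))D_z\phi\|\le1$. Since $\omega_0$ is a projection, $|m_{\omega_0}-f_0|=\epsilon^2\le\epsilon$. By the resolution of the identity,
$$\|\omega_0-\mathsf T(f_0)\|_{\mathcal L^1}\le\int\epsilon\,dz.$$
Conjugation by $D_z$ and the dilation $y=\ell u$ turn $\mathsf H-\mathcal H(z)$ into
$$-i\ell\,\xi\cdot\nabla_u-\tfrac12\ell^2\Delta_u+V_{\rm ext}(x+\ell u)-V_{\rm ext}(x).$$
After division by $\ell\langle z\rangle$, these operators are equicontinuous on the Schwartz space. The spectral theorem therefore gives, for each $n$,
$$\epsilon(z)\le|\mathcal H(z)|^{-n}\|(\mathsf H-\mathcal H(z))^nD_z\phi\|\le C_n\big(\ell\langle z\rangle/|\mathcal H(z)|\big)^n.$$

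Cover $\partial\Omega$ by finitely many bounded open cubes, on each of which some derivative $\partial_j\mathcal H$ is bounded away from zero. Outside these cubes $|\mathcal H|\ge c\langle z\rangle^2$, so $\epsilon\le C\ell\langle z\rangle^{-7}$. This region contributes at most $C\ell$ to both norms in (5.2).

In each cube, $\epsilon\le C(1+\mathcal H^2/\ell^2)^{-1}$. The integral of $\epsilon$ along any segment of the cube in direction $j$ is thus at most $C\ell$. This gives $\int\epsilon\le C\ell$.

Split the remaining part of $m_{\omega_0}-f_0$ into measurable pieces $v$, each supported in one cube. The primitive $J=\int_{-\infty}^{z_j}v\,dz_j$ satisfies $|J|\le C\ell$. If $\chi\in C_c^\infty$ equals $1$ on the cube, then $v=\partial_j(\chi J)-J\partial_j\chi$. So $\|v\|_{Z^{-1}}\le C\ell$, and (5.2) follows.

For the lower bound, note that $\omega_t$ is a projection and $f_t=\mathbf 1_{\Omega_t}$ with $|\Omega_t|=|\Omega|$. Put $S=\mathsf T(f_t)$, so that $0\le S\le1$. Then
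$$\begin{aligned}\operatorname{Tr}|\omega_t-S|&\ge\operatorname{Tr}(2\omega_t-1)(\omega_t-S)\\&=\operatorname{Tr}\omega_t(1-S)+\operatorname{Tr}(1-\omega_t)S\ \ge\ \operatorname{Tr}S(1-S).\end{aligned}$$
Finally,
$$h^3\operatorname{Tr}S(1-S)=\int_{\Omega_t}\int_{\Omega_t^c}G(z-z')\,dz'\,dz.$$
By the Riesz rearrangement inequality, this is at least its value for a ball of volume $|\Omega|$. That value is at least $c'\ell$. ∎

**Corollary 3.** Take $f_0=m_{\omega_0}$. By §2.3 it satisfies (1.2) with constant $CM_0$, and $\delta=\sqrt\hbar$. Apply (1.3), together with
$$\operatorname{Tr}L\omega_tL\le\|LU_tL^{-1}\|^2\operatorname{Tr}L\omega_0L.\qquad∎$$

## 6. Proof of Theorem 4

Left multiplication of $\operatorname{Op}(g)$ by $q$ or $p$ acts on the symbol as $x+\frac{i\hbar}2\nabla_\xi$ or $\xi-\frac{i\hbar}2\nabla_x$, respectively. For right multiplication the signs of the derivative terms are reversed. Since $\|L^{-1}\langle q\rangle^{-2}\|_{\mathcal L^2}=C$, Hölder's inequality gives, as in [BPSS],
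$$\|\operatorname{Op}(g)\|_{\mathcal L^1}\le C\|\langle q\rangle^2L\operatorname{Op}(g)\|_{\mathcal L^2}\le C\sum_{|\beta|\le4}\hbar^{|\beta|}\|\langle z\rangle^4\partial^\beta g\|_{L^2}.\tag{6.1}$$

**Step 1: a commutator bound.** We claim that, for $\rho\in L^1\cap L^\infty$,
$$\|[K*\rho,\operatorname{Op}(f_t)]\|_{\mathcal L^1}\le C\hbar\|\rho\|_{L^1}.\tag{6.2}$$
An estimate of this kind is proved in [LS]. We give a proof that uses only five derivatives.

Let $g=\partial_{\xi_j}f_t\in H^4_4$ and $S=\operatorname{Op}(g)$, so that $[q_j,\operatorname{Op}(f_t)]=i\hbar S$. By (6.1) and the symbol rules, $\|S\|_{\mathcal L^1}+\|SL\|_{\mathcal L^2}\le C$. The symbol of $LSL$ is
$$\big((\langle\xi\rangle^2-\tfrac{\hbar^2}4\Delta_x)^2+\hbar^2(\xi\cdot\nabla_x)^2\big)g=\langle\xi\rangle^4g+\hbar^2g',\qquad\|g'\|_{L^2}\le C.$$
For the first term use $\|\operatorname{Op}(v)\|\le C\|\hat v\|_{L^1}\le C\|v\|_{H^4(\mathbb R^6)}$. For the second use $\|\operatorname{Op}(g')\|\le h^{-3/2}\|g'\|_{L^2}$. This gives $\|LSL\|\le C$.

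Consequently, for multiplication operators $\zeta$ and $\gamma$,
$$\|\zeta S\gamma\|_{\mathcal L^1}\le C\min\big(\|\zeta\|_\infty\|\gamma\|_\infty,\ \|\zeta\|_\infty\|\gamma\|_{L^2},\ \|\zeta\|_{L^2}\|\gamma\|_{L^2}\big).$$
Apply this bound and its adjoint to (2.4), centered at any point $w$. The three entries of the minimum are at most constant multiples of
$$r^{-1}s^{-1/2},\qquad r^{1/2}s^{-1/2}(1-s)^{-3/4},\qquad r^2s^{-5/4}(1-s)^{-3/4}.$$
For $r\ge1$ use the first. For $r<1$ use the second when $s\le r^2/2$, and the third otherwise. We obtain
$$\|[\gamma_1(\cdot-w),\operatorname{Op}(f_t)]\|_{\mathcal L^1}\le C\hbar\min(r^{3/2},r^{-1}).$$
Integration against $|\rho(w)|\,r^{-1-a}\,dr\,dw$ proves (6.2).

**Step 2: consistency.** Let $V=K*\rho_f=\int\hat V(k)e^{ik\cdot x}dk$, where $\hat V=c|k|^{a-3}\hat\rho_f$ with $c\ne0$. Since $\|\rho_f\|_{L^1\cap H^3}\le C$,
$$\int(|k|+|k|^3)|\hat V(k)|\,dk\le C.\tag{6.3}$$
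Define the residual
$$\mathcal R=\partial_t\operatorname{Op}(f)+\tfrac i\hbar[\tfrac12|p|^2+V,\operatorname{Op}(f)]=\tfrac i\hbar[V,\operatorname{Op}(f)]+\operatorname{Op}(\nabla V\cdot\nabla_\xi f).$$
Comparing kernels gives
$$\mathcal R=\int\hat V(k)\,e^{ik\cdot q/2}\operatorname{Op}(g_k)e^{ik\cdot q/2}dk=\operatorname{Op}\Big(\int\hat V(k)e^{ik\cdot x}g_k\,dk\Big),$$
where
$$g_k=i\int_{-1/2}^{1/2}k\cdot\big(\nabla_\xi f(x,\xi)-\nabla_\xi f(x,\xi+s\hbar k)\big)ds.$$

Suppose first that $\hbar|k|\ge1$. Translations of the symbol are unitary conjugations, so
$$\|\operatorname{Op}(g_k)\|_{\mathcal L^1}\le C|k|\le C\hbar^2|k|^3.$$
Suppose next that $\hbar|k|<1$. In the Taylor expansion of the integrand, the term linear in $s$ integrates to zero. Hence $\|\langle z\rangle^4\partial^\beta g_k\|_{L^2}\le C\hbar^2|k|^3$ for $|\beta|\le1$. For $2\le|\beta|\le4$ the same norm is at most $C|k|$, and (6.1) supplies the factor $\hbar^2$.

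In both cases $\|\operatorname{Op}(g_k)\|_{\mathcal L^1}\le C\hbar^2(|k|+|k|^3)$. By (6.3),
$$\|\mathcal R\|_{\mathcal L^1}\le C\hbar^2.\tag{6.4}$$

**Step 3: the upper bound.** The difference $A_t=\omega_t-\operatorname{Op}(f_t)$ solves
$$\partial_tA+\tfrac i\hbar[H_t,A]=-\tfrac i\hbar[K*\rho_A,\operatorname{Op}(f)]-\mathcal R.\tag{6.5}$$
By (6.2), (6.4) and $\|\rho_A\|_{L^1}\le\|A\|_{\mathcal L^1}$, the right side has $\mathcal L^1$ norm at most $C(\|A\|_{\mathcal L^1}+\hbar^2)$. Conjugate by $U_t$ and apply Grönwall's lemma.

**Step 4: the lower bound.** Suppose that $\sup_t\|A_t\|_{\mathcal L^1}=o(\hbar^2)$ along a sequence $\hbar\to0$. Let $g\in C_c^\infty((0,T)\times\mathbb R^6)$. Multiply (6.5) by $h^3\operatorname{Op}(g_t)$, take the trace, and integrate in time. Move the time derivative and the commutator with $H_t=\frac12|p|^2+V+K*\rho_A$ onto $\operatorname{Op}(g_t)$.

The operators $\operatorname{Op}(g)$, $\operatorname{Op}(\partial_tg)$ and $\frac i\hbar[\frac12|p|^2+V,\operatorname{Op}(g)]$ are uniformly bounded, the last one by (6.3). Hardy's inequality gives
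$$\|[K*\rho_A,\operatorname{Op}(g)]\|\le C\hbar^{-1}\|\rho_A\|_{L^1},$$
so this part of $H_t$ contributes $O(\hbar^{-2}\|A\|_{\mathcal L^1}^2)=o(\hbar^2)$. Using (6.2) for the remaining commutator, we conclude that
$$\int_0^Th^3\operatorname{Tr}\big(\mathcal R\operatorname{Op}(g)\big)\,dt=o(\hbar^2).$$

On the other hand, $\hbar^{-2}g_k\to-\frac i{24}(k\cdot\nabla_\xi)^3f$ in $L^2$, and $\|\hbar^{-2}g_k\|_{L^2}\le C|k|^3$. Since $g$ is arbitrary, dominated convergence shows that
$$\sum_{j,l,n}\partial_{x_j}\partial_{x_l}\partial_{x_n}V\ \partial_{\xi_j}\partial_{\xi_l}\partial_{\xi_n}f=0$$
for almost every $t$. Fix such a $t$ and take the Fourier transform in $\xi$:
$$\nabla^3V(x)[\eta,\eta,\eta]\int f(x,\xi)e^{-i\eta\cdot\xi}d\xi=0.$$
The integral is continuous in $\eta$ and equals $\rho_f(x)$ at $\eta=0$. Hence $\nabla^3V=0$ almost everywhere on $\{\rho_f\ne0\}$. Also $\nabla\rho_f=0$ almost everywhere on $\{\rho_f=0\}$. Therefore
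$$0=\int\nabla\rho_f\cdot\nabla\Delta V\,dx=c''\int|k|^{1+a}|\hat\rho_f(k)|^2dk,\qquad c''\ne0.$$
So $\rho_{f_t}=0$, which contradicts $\int f_t=\int f_0\neq0$. ∎
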